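\documentclass[a4paper,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cD}{\mathscr D}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}
\newcommand{\dO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\mat}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
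\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exABC}{Example}
\renewcommand{\theexABC}{\Alph{exABC}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Frobenius chords and optimal towers]{Frobenius chords of conics, \'etale optimal towers,\\ and Elkies's modularity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- For every prime power $q\geq 4$ we attach to a pair of conics over $\bF_q$ an explicit recursive tower of projective curves. All its steps are \'etale, and it attains the Drinfeld--Vl\u{a}du\c{t} bound over $\bF_{q^2}$.

No tower of elliptic, Shimura or Drinfeld modular curves dominates these towers. This disproves Elkies's conjecture that every optimal recursive tower is of one of these three kinds. Over $\bF_{49}$ we obtain a counterexample defined by a single equation in two variables.
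\end{quotation}

\setcounter{tocdepth}{1} {\scriptsize \tableofcontents}

\section{Introduction}

A curve of large genus $g$ over $\bF_{q^2}$ has at most $(q-1+o(1))g$ rational points, by a theorem of Drinfeld and Vl\u{a}du\c{t} \cite{DV}. A tower of curves attaining this bound is called \emph{optimal}. The first optimal towers were reductions of modular curves, found by Ihara \cite{ihara} and by Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ}. Garcia and Stichtenoth \cite{GS95,GS96} later obtained optimal towers by iterating one explicit equation, with no reference to a moduli problem.

Elkies \cite{elkies:modular,elkies:drinfeld} showed that these towers are modular as well. He also isolated their common shape: a curve $C$, an irreducible correspondence $\Phi\subseteq C\times C$ of bidegree $(l,l)$, and a set of rational points each of which corresponds to $l$ distinct points of the same set. The $n$-th curve of the tower consists of the tuples $(P_1,\ldots,P_n)\in C^n$ with $(P_j,P_{j+1})\in\Phi$ for all $j$. We call such towers \emph{recursive}. In the last section of \cite{elkies:modular} he speculated that every optimal recursive tower is modular, the modular curves of that paper being elliptic, Shimura and Drinfeld modular curves. This has become known as Elkies's modularity conjecture. For further optimal towers consistent with it see \cite{LMS,GSR,BBN}, and for a survey see \cite[\S4]{beelen}.

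\smallskip

In this paper we construct counterexamples over $\bF_{q^2}$ for all $q\geq 4$, see Theorem~\ref{thm:tower} for the towers and Theorem~\ref{thm:nonmodular} for the comparison with modular curves. The construction resembles Poncelet's. We fix two conics $X$ and $Y$ over $\bF_q$ that meet in four rational points. The curve $C_n$ parametrizes polygonal paths with $n$ sides and vertices on $X$, such that every side meets $Y$ in a point and its image under Frobenius. The maps $C_{n+1}\to C_n$ are \'etale of degree $q$, and
\[
g(C_n)=1+(q-1)q^{n-1},\qquad \#C_n(\bF_{q^2})\geq (q-1)^2q^{n-1}.
\]
In coordinates the counterexamples look as follows.

\begin{exABC}[Example~\ref{ex:general}]
Let $a,b\in\bF_q\setminus\{0,1\}$ be distinct, and put
\[
F(x,y)=\frac{(1-b)\,y^{q+1}}{x}+\frac{b\,(y-1)^{q+1}}{x-1}-\frac{(y-b)^{q+1}}{x-a}.
\]
The conditions $F(x_{i-1},y_i)=F(x_i,y_i)=0$, with $x_i\neq x_{i-1}$ and $y_{i+1}\neq y_i$, define an \'etale tower that is optimal over $\bF_{q^2}$ and is not elliptic, Shimura or Drinfeld modular.
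\end{exABC}

\begin{exABC}[Theorem~\ref{thm:49}]
Put $f(T)=T(T-1)(T^2+T-1)^3$. The recursion
\[
f(h_{i+1})=f\Big(\frac{h_i}{h_i-1}\Big),\qquad h_{i+1}\neq\frac{h_i}{h_i-1},
\]
defines a tower with steps of degree $7$ that is optimal over $\bF_{49}$ and is not elliptic, Shimura or Drinfeld modular.
\end{exABC}

The towers of \cite{GS95,GS96} exist over all fields of square order, but are wildly ramified. The explicit tame optimal towers of \cite{elkies:modular,LMS,GSR} require fields of small degree over the prime field. We know of no earlier explicit equations for tame optimal towers over all $\bF_{q^2}$ with $q\geq 4$.

\smallskip

We would like to be precise about what is disproved. A fourth source of optimal curves is known: Papikian \cite{papikian} proved that modular curves of $\cD$-elliptic sheaves \cite{LRS}, which belong to quaternion division algebras over function fields, attain the Drinfeld--Vl\u{a}du\c{t} bound. This is the earlier work closest to ours. Our towers have monodromy in $\PGL_2(\bF_q[[t]])$, and we expect the $C_n$ to be curves of this fourth kind, although we neither prove nor use this. Thus we refute the conjecture for Elkies's list of modular curves. The weaker statement in which curves of $\cD$-elliptic sheaves are also admitted is not decided here.

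\smallskip

The computation of ramification and rational points in Sections~\S\ref{sec:chords} and~\S\ref{sec:tower} is elementary. Irreducibility needs more, since an \'etale tower has no totally ramified place. In Section~\S\ref{sec:monodromy} we attach $2\times2$ matrices to the points of $X$ and $Y$, and refactor the product of two of them in the opposite order. This identifies our polygonal paths with paths in a Bruhat--Tits tree. The technique of refactoring quaternions over $\bF_q(t)$ with different linear norms is taken from the construction of lattices on products of trees in \cite{SV,RSV}. The underlying map on a pair of conics is a Yang--Baxter map of Adler, Bobenko and Suris \cite{ABS}. In Section~\S\ref{sec:modular} we show that the resulting monodromy group does not occur for an \'etale tower of elliptic, Shimura or Drinfeld modular curves. Section~\S\ref{sec:line} derives the second example from the first.

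\section{Frobenius chords of a conic}\label{sec:chords}

We fix a power $q\geq4$ of a prime $p$ and an algebraic closure $k$ of $\bF_q$. We write $y^\sigma$ for the point or vector obtained from $y$ by raising its coordinates to the $q$-th power.

\subsection{The pair of conics}
Let $X,Y\subseteq\bP^2$ be smooth conics over $\bF_q$ such that
\[
B=X\cap Y
\]
consists of four distinct $\bF_q$-rational points. By B\'ezout's theorem, $X$ and $Y$ meet transversally.

\begin{rmk}
Such pairs exist. The conics through the three coordinate points and $(1:1:1)$ are
\[
a_0v_1v_2+a_1v_0v_2+a_2v_0v_1=0,\qquad a_0+a_1+a_2=0.
\]
In every characteristic, such a conic is smooth if and only if $a_0a_1a_2\neq0$. So the pencil has $q-2\geq2$ smooth members over $\bF_q$.
\end{rmk}

\subsection{The incidence curve}

\begin{defi}
The \textbf{Frobenius chord} of $y\in Y$ is the line $\ell(y)$ that cuts out the divisor $y+y^\sigma$ on $Y$. We set
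\[
Z=\{(x,y)\in X\times Y \ ;\ x\in\ell(y)\}
\]
and denote the first projection by $\pi:Z\to X$.
\end{defi}

In coordinates over $\bF_q$ in which $Y=\{(1:y:y^2)\}$, the curve $Z$ is defined by
\begin{equation}\label{eq:chord}
v_0\,y^{q+1}-v_1(y^q+y)+v_2=0,\qquad x=(v_0:v_1:v_2)\in X.
\end{equation}
It is a divisor of bidegree $(2,q+1)$ on $X\times Y\simeq\bP^1\times\bP^1$.

\begin{prop}\label{prop:Z}
The incidence curve has the following properties.
\begin{enumerate}
\item The map $\pi$ is finite of degree $q+1$ and \'etale over $X\setminus B$. The only point above $b\in B$ is $(b,b)$.
\item The curve $Z$ is smooth and geometrically irreducible of genus $q$.
\item There is a nontrivial involution $w$ of $Z$, defined over $\bF_q$, such that $w(x,y)=(x',y)$ whenever $\ell(y)$ cuts out $x+x'$ on $X$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $x\notin B$, so that $v_0v_2\neq v_1^2$. The left hand side of \eqref{eq:chord} equals
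\[
y(v_0y^q-v_1)-(v_1y^q-v_2),
\]
and its derivative in $y$ is $v_0y^q-v_1$. At a finite multiple root both brackets vanish, which forces $v_0v_2=v_1^2$. The point $y=\infty$ is a root only if $v_0=0$, and then it is simple because $v_1\neq0$. So there are $q+1$ distinct roots.

A point $b\in B$ is rational, so we may assume $b=(1:0:0)$. The equation of its fibre is $y^{q+1}=0$.

(2) It suffices to check smoothness at $(b,b)$. On $X\times\{b\}$ the equation \eqref{eq:chord} restricts to $v_2$, the equation of the tangent to $Y$ at $b$. By transversality this has a simple zero on $X$ at $b$. Hence $Z$ is smooth. A smooth divisor of bidegree $(2,q+1)$ is geometrically connected of genus $q$.

(3) The projection $Z\to Y$ has degree $2$. It is separable because $Z$ has positive genus, and $w$ is its covering involution.
\end{proof}

\subsection{The split points}

\begin{lem}\label{lem:S}
The set $S=\pi^{-1}(X(\bF_q))\subseteq Z(k)$ has $(q-1)^2$ elements, is contained in $Z(\bF_{q^2})$, and is stable under $w$.
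\end{lem}
\begin{proof}
By Proposition~\ref{prop:Z} we have $\#S=(q-3)(q+1)+4=(q-1)^2$.

Let $(x,y)\in S$. We claim that $\ell(y)$ is defined over $\bF_q$. If $x\in B$, then $y=x$ is rational and the claim is clear. Otherwise $x\neq y^\sigma$. Both $\ell(y)$ and $\ell(y)^\sigma=\ell(y^\sigma)$ contain the two points $x=x^\sigma$ and $y^\sigma$, so these lines coincide.

It follows that $y+y^\sigma=y^\sigma+y^{\sigma^2}$ as divisors, hence $y\in Y(\bF_{q^2})$. Moreover, a rational line through a rational point of $X$ has a rational residual intersection with $X$. Therefore $w(x,y)\in S$.
\end{proof}

\section{The tower}\label{sec:tower}

We think of $z\in Z$ as an oriented edge from $\pi(z)$ to $\pi(wz)$, with opposite edge $wz$. The tower consists of the curves of paths without backtracking.

\subsection{Paths of length two}
Set $C_1=Z$. The curve
\[
\{(z,z')\in Z\times Z\ ;\ \pi(wz)=\pi(z')\}
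\]
has the graph of $w$ as one of its components. Let $C_2$ be the normalization of the union of the other components. The two projections induce maps
\[
\alpha,\beta:C_2\to C_1,\qquad \alpha(z,z')=z,\quad\beta(z,z')=z'.
\]

\begin{lem}\label{lem:C2}
The maps $\alpha$ and $\beta$ are finite \'etale of degree $q$. We have $\alpha^{-1}(S)=\beta^{-1}(S)$, and this set is contained in $C_2(\bF_{q^2})$.
\end{lem}
\begin{proof}
The substitution $(z,z')\mapsto(wz,z')$ identifies the above curve with $Z\times_XZ$, and the graph of $w$ with the diagonal. Over $X\setminus B$ this fibre product is \'etale of degree $q+1$ over both factors.

Above $b\in B$ the map $\pi$ is totally and tamely ramified. By Hensel's lemma it is given by $u\mapsto u^{q+1}$ in suitable formal parameters over $\bF_q$. The complete local ring of $Z\times_XZ$ at its unique point above $b$ is therefore
\[
\bF_q[[u,u']]/(u'^{\,q+1}-u^{q+1}).
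\]
Its branches are $u'=\zeta u$ with $\zeta^{q+1}=1$. They are defined over $\bF_{q^2}$, and each projects isomorphically to both factors. The branch $\zeta=1$ is the diagonal. This proves the first assertion.

Since $S$ is $w$-stable, each of the conditions $z\in S$ and $z'\in S$ says that the middle vertex $\pi(wz)=\pi(z')$ lies in $X(\bF_q)$. If this vertex is not in $B$, the point of $C_2$ is just the pair $(z,z')$, which is $\bF_{q^2}$-rational by Lemma~\ref{lem:S}. If it is in $B$, the point is one of the branches just described.
\end{proof}

\subsection{Genus and rational points}
For $n\geq2$ we define the iterated fibre product
\[
C_n=\{(P_1,\ldots,P_{n-1})\in C_2^{\,n-1}\ ;\ \beta(P_j)=\alpha(P_{j+1})\text{ for all }j\}.
\]
The map $C_{n+1}\to C_n$ forgets the last edge.

\begin{rmk}\label{rmk:basechange}
For $1\leq m\leq n$, the cover $C_{n+1}\to C_n$ is the base change of $C_{m+1}\to C_m$ along the map $C_n\to C_m$ that keeps the last $m$ edges.
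\end{rmk}

\begin{thm}\label{thm:tower}
Let $X,Y$ be smooth conics over $\bF_q$ that meet in four distinct rational points.
\begin{enumerate}
\item The curves $C_n$ are smooth, projective and geometrically irreducible, and $C_{n+1}\to C_n$ is \'etale of degree $q$.
\item For all $n\geq 1$ we have
\[
g(C_n)=1+(q-1)q^{n-1}\qquad\text{and}\qquad \#C_n(\bF_{q^2})\geq(q-1)\big(g(C_n)-1\big).
\]
In particular, the tower is optimal over $\bF_{q^2}$.
\item The tower $(C_n)_{n\geq2}$ is recursive in the sense of Elkies, with bottom curve $C_2$, correspondence $\Phi=C_3\subseteq C_2\times C_2$ of bidegree $(q,q)$, and set of rational points $\alpha^{-1}(S)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The map $C_{n+1}\to C_n$ is a base change of $\alpha$, hence \'etale of degree $q$ by Lemma~\ref{lem:C2}. Geometric irreducibility will be proved in Proposition~\ref{prop:irreducible}, without using (2) or (3).

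(2) Since $C_n\to C_1$ is \'etale of degree $q^{n-1}$, we have $g(C_n)-1=q^{n-1}(q-1)$. If $(P_1,\ldots,P_{n-1})$ lies above $S$, then Lemma~\ref{lem:C2} shows inductively that every $P_j$ belongs to $\alpha^{-1}(S)$, and so is $\bF_{q^2}$-rational. There are $(q-1)^2q^{n-1}$ such points.

(3) The two projections $C_3\to C_2$ are base changes of $\alpha$ and $\beta$, and $C_3$ is irreducible by (1). A point $P\in\alpha^{-1}(S)$ corresponds to the $q$ distinct points of $\alpha^{-1}(\beta(P))$, and these lie in $\alpha^{-1}(S)$. The curve of $n$-tuples defined by $\Phi$ is $C_{n+1}$ by definition.
\end{proof}

\subsection{A concrete model}

\begin{ex}\label{ex:general}
For distinct $a,b\in\bF_q\setminus\{0,1\}$ we parametrize
\[
X=\Big\{\Big(\frac1x:\frac1{x-1}:\frac1{x-a}\Big)\Big\},\qquad
Y=\Big\{\Big(\frac1y:\frac1{y-1}:\frac1{y-b}\Big)\Big\}.
\]
These are distinct smooth conics through the coordinate points and $(1:1:1)$. The identity $(1-b)T+b(T-1)-(T-b)=0$, applied to $T=y^q$ and $T=y$, shows that $\ell(y)$ is the line
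\[
(1-b)\,y^{q+1}v_0+b\,(y-1)^{q+1}v_1-(y-b)^{q+1}v_2=0.
\]
So $Z$ is the curve $F(x,y)=0$ of the introduction. The function field of $C_n$ is generated by $x_0,y_1,x_1,\ldots,y_n,x_n$, subject to
\[
F(x_{i-1},y_i)=F(x_i,y_i)=0,\qquad x_i\neq x_{i-1},\qquad y_{i+1}\neq y_i.
\]
\end{ex}

\section{The monodromy of the tower}\label{sec:monodromy}

\subsection{Generic paths}
Let $K=k(X)$, let $\Omega$ be an algebraic closure of $K$, and set $\Gamma=\Aut(\Omega/K)$. We call an $\Omega$-point of a curve \textbf{generic} if it is not a $k$-point. Both coordinates of a generic point of $Z$ are generic. Let $x_0\in X(K)$ be the tautological point.

\begin{nota}
We map $C_n$ to $X$ by the initial vertex, and write $\Pi_n\subseteq C_n(\Omega)$ for the fibre above $x_0$. Its elements are the paths
\[
(x_0,y_1,x_1,\ldots,y_n,x_n)
\]
with $(x_{i-1},y_i)\in Z(\Omega)$, with $w(x_{i-1},y_i)=(x_i,y_i)$, and with $y_{i+1}\neq y_i$. The $\Gamma$-orbits on $\Pi_n$ correspond to the geometric components of $C_n$.
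\end{nota}

\begin{nota}
We set $R=\bF_q[[t]]$ and $\dO=\Omega[[t]]$. The Frobenius $\sigma$ acts on $\dO$ coefficientwise, with fixed ring $R$. Points of $\bP^2(\Omega)$ will be represented by vectors in $\Omega^3$ denoted by the same letter, and we choose $x_0\in K^3$.
\end{nota}

\subsection{Refactorization}
We take three points of $B$ as coordinate points. Let $Q_X$ and $Q_Y$ be quadratic forms over $\bF_q$ defining $X$ and $Y$. Then
\[
Q_Y+tQ_X=a_0v_1v_2+a_1v_0v_2+a_2v_0v_1,
\]
where $a_i\in R^\times$ because $Y$ is smooth. For $v\in\Omega^3$ we put $u_i=v_i/a_i\in\dO$ and
\[
M(v)=\mat{u_0}{u_0+u_1}{-u_0-u_2}{-u_0}.
\]
The map $M$ is $\Omega$-linear, it is injective modulo $t$, and $M(v)^\sigma=M(v^\sigma)$. The matrix $M(v)$ has trace $0$ and determinant $u_0u_1+u_0u_2+u_1u_2$. With $\ep=-(a_0a_1a_2)^{-1}\in R^\times$ we obtain
\begin{equation}\label{eq:square}
M(v)^2=-\det M(v)=\ep\big(Q_Y(v)+tQ_X(v)\big).
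\end{equation}
For a generic point $x$ of $X$ this shows $M(x)\in\GL_2(\dO)$. For a generic point $y$ of $Y$ it shows $M(y)^2\in t\dO^\times$.

\begin{lem}\label{lem:refactor}
Let $(x,y)\in Z(\Omega)$ be generic and $w(x,y)=(x',y)$. Then there is $c\in\Omega^\times$ with
\[
M(y^\sigma)\,M(x)=c\,M(x')\,M(y).
\]
\end{lem}
\begin{proof}
The vectors $y,y^\sigma$ form a basis of the plane underlying $\ell(y)$. Write $x=ay+by^\sigma$ and $x'=a'y+b'y^\sigma$. All four coefficients are nonzero because $x,x'\notin Y$. As $\ell(y)$ cuts out $x+x'$ on $X$, there is $\kappa\in\Omega^\times$ with
\[
Q_X(\lambda y+\mu y^\sigma)=\kappa\,(b\lambda-a\mu)(b'\lambda-a'\mu).
\]
Now \eqref{eq:square} gives $M(y)^2=\ep\kappa bb't$ and $M(y^\sigma)^2=\ep\kappa aa't$. Hence
\begin{align*}
M(y^\sigma)M(x)&=a\,\big(M(y^\sigma)M(y)+\ep\kappa a'bt\big),\\
M(x')M(y)&=b'\big(M(y^\sigma)M(y)+\ep\kappa a'bt\big). \qedhere
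\end{align*}
\end{proof}

\subsection{The Galois representation}

\begin{prop}\label{prop:rho}
There is a continuous homomorphism $\rho:\Gamma\to\GL_2(R)$ with the following properties.
\begin{enumerate}
\item The determinant of $\rho$ takes values in $\bF_q^\times$.
\item There are $\Gamma$-equivariant bijections $\Pi_n\simeq\bP^1(R/t^n)$, under which forgetting the last edge becomes reduction.
\end{enumerate}
\end{prop}
\begin{proof}
There is $\psi\in\GL_2(\dO)$ with
\[
\psi^\sigma=M(x_0)\,\psi.
\]
Indeed, a solution modulo $t$ exists by Lang's theorem \cite{lang}, and each further coefficient is found by solving Artin--Schreier equations in $\Omega$. For $\gamma\in\Gamma$ the matrix $\gamma(\psi)$ is another solution. So $\rho(\gamma)=\psi^{-1}\gamma(\psi)$ is fixed by $\sigma$, and this defines a continuous homomorphism to $\GL_2(R)$.

(1) By \eqref{eq:square}, the determinant $\delta=\det\psi$ satisfies $\delta^\sigma=-\ep\, Q_Y(x_0)\,\delta$. Choose $\eta\in k[[t]]^\times$ with $\eta^\sigma=-\ep\eta$, and $\theta\in\Omega^\times$ with $\theta^{q-1}=Q_Y(x_0)$. Then $\delta\in\eta\theta R^\times$, and therefore $\det\rho(\gamma)=\gamma(\theta)/\theta\in\bF_q^\times$.

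(2) To a path in $\Pi_n$ we attach matrices and $\dO$-lattices
\[
\psi_i=M(y_i)\cdots M(y_1)\,\psi,\qquad \Lambda_i=\psi_i^{-1}\dO^2,\qquad 0\leq i\leq n.
\]
The lattices do not depend on the choice of representing vectors. They form a chain $\dO^2=\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda_n$ with quotients of length $1$. By Lemma~\ref{lem:refactor} and induction,
\[
\psi_i^\sigma\in\Omega^\times\cdot M(x_i)\,\psi_i.
\]
Since $M(x_i)\in\GL_2(\dO)$, each $\Lambda_i$ is $\sigma$-stable. The $\sigma$-stable subspace $\Lambda_i/\dO^2$ of $t^{-i}\dO^2/\dO^2$ is defined over $\bF_q$. Hence $\Lambda_i$ is spanned by a unique $R$-lattice $L_i\subseteq\bF_q((t))^2$.

Fix the path up to $x_{i-1}$, and let $y$ run through the $q+1$ points with $(x_{i-1},y)\in Z(\Omega)$. The lattice $M(y)^{-1}\dO^2$ determines the kernel of $M(y)$ modulo $t$. A nonzero nilpotent $2\times 2$ matrix is determined up to a scalar by its kernel, so the lattice determines $y$. Thus these points $y$ give all $q+1$ lattices that contain $L_{i-1}$ with colength $1$. For $i\geq 2$ the backtracking choice $y=y_{i-1}$ gives $t^{-1}L_{i-2}$, because $M(y)^2\in t\dO^\times$.

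Consequently $\Pi_n$ is in bijection with the paths of length $n$ without backtracking that start at $[R^2]$ in the Bruhat--Tits tree of $\PGL_2(\bF_q((t)))$. These correspond to $\bP^1(R/t^n)$ via $L_n\mapsto t^nL_n/t^nR^2$, see \cite[II.1.1]{serre}.

Finally, $\gamma\in\Gamma$ preserves $\Lambda_n$, which is spanned by $L_n$. Applying $\gamma$ to the definition of $\Lambda_n$ and using $\gamma(\psi)=\psi\rho(\gamma)$, we see that the lattice of the conjugate path is $\rho(\gamma)\Lambda_n$.
\end{proof}

\begin{nota}
Let $G\subseteq\PGL_2(R)$ be the image of $\Gamma$, and let $G(n)$ be the kernel of $G\to\PGL_2(R/t^n)$. The group $G(1)$ is an open pro-$p$ subgroup of $G$.
\end{nota}

\subsection{Irreducibility}

\begin{lem}\label{lem:level1}
The map $G\to\PGL_2(\bF_q)$ is surjective.
\end{lem}
\begin{proof}
Its image $\bar G$ is the geometric monodromy group of $\pi$. Since $X_k$ is simply connected, $\bar G$ is generated by the inertia groups above $B$, and these are cyclic of order $q+1$. By Dickson's classification, see \cite[II.8.27]{huppert} applied to $\PSL_2(\bF_{q^2})$, a subgroup of $\PGL_2(\bF_q)$ with an element of order $q+1\geq5$ is cyclic, dihedral, or the whole group. A dihedral group is not generated by elements of order greater than $2$.

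Suppose that $\bar G$ is cyclic. Then $\pi$ is Galois over $k$, and $Z_k$ has an automorphism $\tau$ of order $q+1$ that fixes the four points $(b,b)$. A curve of genus at least $2$ has at most one map of degree $2$ to $\bP^1$, up to $\Aut(\bP^1)$. So $\tau$ descends to an automorphism of $Y_k$. This automorphism fixes $B$ pointwise and is therefore trivial. Hence $\tau\in\{1,w\}$, a contradiction.
\end{proof}

\begin{prop}\label{prop:irreducible}
The group $G$ acts transitively on $\bP^1(R/t^n)$ for all $n\geq1$. Equivalently, all $C_n$ are geometrically irreducible.
\end{prop}
\begin{proof}
The monodromy group of $\pi$ is $2$-transitive by Lemma~\ref{lem:level1}. So $Z\times_XZ$ has only one geometric component besides the diagonal, and the assertion holds for $n\leq2$. Assume that it holds for some $m\geq2$ and fails for $m+1$.

Let $H\subseteq G$ be the stabiliser of $(1:0)\in\bP^1(R/t^m)$. Its elements act on the $q$ lifts $(1:t^ms)\in\bP^1(R/t^{m+1})$, with $s\in\bF_q$, by affine maps:
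\[
\mat{a}{b}{t^mc}{d}:\quad s\longmapsto\frac{d(0)s+c(0)}{a(0)}.
\]
The character $d(0)/a(0)$ maps the stabiliser of $(1:0)\in\bP^1(\bF_q)$ onto $\bF_q^\times$, by Lemma~\ref{lem:level1}. The subgroup $H$ has index $q^{m-1}$ in that stabiliser, so it maps onto $\bF_q^\times$ as well. Therefore the translations induced by $H$ form an $\bF_q$-subspace of $\bF_q$. It is zero, because $H$ is not transitive on the lifts. So the geometric monodromy group of $C_{m+1}\to C_m$ has order $q-1$. Remark~\ref{rmk:basechange} now yields:
\begin{itemize}
\item[$(\ast)$] If $n\geq m$ and $g\in G$ fixes a point of $\bP^1(R/t^n)$, then the permutation induced by $g$ on its $q$ lifts to $\bP^1(R/t^{n+1})$ has order prime to $p$.
\end{itemize}
By $(\ast)$ and induction on $n$, the pro-$p$ group $G(m)$ acts trivially on every $\bP^1(R/t^n)$. Hence $G(m)=1$, and $G$ is finite.

By Lemma~\ref{lem:level1}, the finite group $G$ contains an element $g$ of order $p$. Lift it to $A\in\rho(\Gamma)$. Since $A^p$ is a scalar, $A$ has a single eigenvalue $\mu$. We have $\mu^2=\det A\in\bF_q^\times$ and $\mu^p\in R$, so $\mu\in\bF_q^\times$. Thus $\mu^{-1}A$ is unipotent. In a suitable basis of $R^2$ the element $g$ acts by
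\[
(1:s)\longmapsto\Big(1:\frac{s}{1+es}\Big)\qquad\text{with }0\neq e\in R.
\]
Take $s=t^m$ and $n=2m+\ord_t(e)$. Then $g$ fixes $(1:s)$ modulo $t^n$ but not modulo $t^{n+1}$. As $g$ has order $p$, this contradicts $(\ast)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:tower}.

\begin{cor}\label{cor:notanalytic}
No open subgroup of $G$ is the image of a compact $p$-adic Lie group under a continuous homomorphism. In particular, $G$ is infinite.
\end{cor}
\begin{proof}
A compact $p$-adic Lie group of dimension $d$ has arbitrarily small open uniform subgroups $U$, and these satisfy $(U:U^{p^j})=p^{dj}$, see \cite[Chapters 4 and 8]{DDMS}. So suppose that such a $U$ maps onto an open subgroup $H\subseteq G(1)$.

Because $(1+tA)^{p^j}=1+t^{p^j}A^{p^j}$, the group $U^{p^j}$ maps into $G(p^j)$. Together with Proposition~\ref{prop:irreducible} this gives
\[
q^{p^j}\leq\#\bP^1(R/t^{p^j})\leq\big(G:G(p^j)\big)\leq(G:H)\cdot p^{dj},
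\]
which is false for large $j$.
\end{proof}

\section{Comparison with modular towers}\label{sec:modular}

\subsection{Modular function fields}
The modular curves considered by Elkies belong to a global field $F$ and a quaternion algebra $D/F$ of one of the following kinds.
\begin{itemize}
\item \emph{Elliptic and Shimura case:} $F$ is totally real, and $D$ splits at exactly one real place. The elliptic case is $D=\mathrm M_2(\bQ)$.
\item \emph{Drinfeld case:} $F$ is a function field with a chosen infinite place, and $D=\mathrm M_2(F)$.
\end{itemize}
Let $\fp$ be a finite place at which $D$ splits, with an embedding of its residue field into $k$. Let $\bA$ be the ring of ad\`eles away from $\fp$ and from the infinite places. For a sufficiently small compact open subgroup $U\subseteq(D\otimes\bA)^\times$, the compactified modular curve of level $U$, with maximal level at $\fp$, has good reduction at $\fp$. We choose compatible connected components $X_U$ of these reductions over $k$.

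\begin{defi}
A \textbf{modular function field} is a field of the form $\cM=\bigcup_Uk(X_U)$. A tower of curves is \textbf{modular} if the union of its function fields over $k$ admits a $k$-embedding into a modular function field.
\end{defi}

\begin{rmk}
This definition is deliberately wide. It covers towers of reductions of elliptic, Shimura or Drinfeld modular curves with their degeneracy maps, as well as their twists and their Atkin--Lehner quotients. It also covers every tower dominated by one of these.
\end{rmk}

We need two standard facts about modular curves; see \cite{DR} for the elliptic case, \cite{carayol} for the Shimura case, and \cite{drinfeld,gekeler} for the Drinfeld case. Let $U^1\subseteq U$ be the subgroup of elements of reduced norm $1$.
\begin{enumerate}
\item[(M1)] The extension $\cM/k(X_U)$ is Galois, and $U^1$ acts on $\cM$ through a continuous homomorphism onto an open subgroup of the Galois group.
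\item[(M2)] In the Drinfeld case there are a nontrivial valuation of $\cM/k$ and a conjugate $N\subseteq\GL_2(\bA)$ of the group of unipotent upper triangular matrices such that $U\cap N$ fixes the valuation.
\end{enumerate}
The first fact expresses that the group acts on the set of components through the reduced norm. The valuation in the second is the reduction of a cusp.

\begin{thm}\label{thm:nonmodular}
Let $(C_n)$ be one of the towers of Theorem~\ref{thm:tower}. Then the field $\cL=\bigcup_nk(C_n)$ has no $k$-embedding into a finite extension of a modular function field.

In particular, for every $q\geq4$ there is an optimal recursive tower over $\bF_{q^2}$ that is not elliptic, Shimura or Drinfeld modular.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:nonmodular}}
We assume that $\cL\subseteq\cM'$, where $\cM'/\cM$ is finite, and derive a contradiction.

\subsubsection{A homomorphism to $G$}
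Fix a small $U$. Choose a finite extension $E$ of $k(X_U)$ inside $\cM'$ that contains $k(C_1)$ and satisfies $\cM'=E\cM$. By (M1) the extension $\cM'/E$ is Galois, and restriction identifies
\[
\Delta=\Gal(\cM'/E)
\]
with an open subgroup of $\Gal(\cM/k(X_U))$.

The field $E$ is finite over $K$. We may therefore embed $\cM'$ into $\Omega$ over $K$, and $\Gamma_E=\Aut(\Omega/E)$ is open in $\Gamma$. The inclusion $\cL\subseteq\Omega$ is a point
\[
\xi\in\varprojlim\Pi_n=\bP^1(R).
\]
The compact group $\Gamma$ is transitive on $\bP^1(R)$ by Proposition~\ref{prop:irreducible}, so the orbit $\Gamma_E\xi$ is infinite. As $\cM'/E$ is normal, $\Aut(\Omega/\cM')$ fixes this orbit pointwise. An element of $\PGL_2(R)$ with three fixed points is trivial. Hence $\Gamma_E\to G$ factors through a continuous homomorphism with open image
\[
\ph:\Delta\to G.
\]

\subsubsection{Inertia}\label{sec:inertia}
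Since $C_n\to C_1$ is \'etale, the field $E\cdot k(C_n)$ and all its conjugates over $E$ are everywhere unramified over $E$. So every inertia subgroup of $\Delta$ fixes $\Gamma_E\xi$ pointwise, and therefore lies in $\ker\ph$.

\subsubsection{Reduction to finitely many places}
By (M1) there is an open subgroup $V\subseteq U^1$ that maps onto an open subgroup of $\Delta$. We also write $\ph$ for the composite $V\to G$, whose image is open. After shrinking $V$ we may assume that $\ph(V)\subseteq G(1)$, and that $V=\prod_vV_v$ where, for some finite set of places $\Sigma$,
\begin{enumerate}
\item[(i)] $V_v=\SL_2(\fo_v)$ for $v\notin\Sigma$, and the residue field at $v$ has more than three elements,
\item[(ii)] $V_v$ is a pro-$l_v$ group for $v\in\Sigma$, where $l_v$ is the residue characteristic of $v$.
\end{enumerate}
The groups in (i) are perfect, so they map trivially to the pro-$p$ group $G(1)$. The groups in (ii) with $l_v\neq p$ map trivially as well. By continuity,
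\[
\ph(V)=\ph(W)\qquad\text{with}\qquad W=\prod_{v\in\Sigma,\ l_v=p}V_v.
\]

\subsubsection{The elliptic and the Shimura case}
Here $W$ is a compact $p$-adic Lie group. This contradicts Corollary~\ref{cor:notanalytic}.

\subsubsection{The Drinfeld case}
The valuation in (M2) has only finitely many extensions to $\cM'$. So an open subgroup of $V\cap N$ fixes one of them. As $k$ is algebraically closed, this subgroup acts through an inertia group, and it is killed by $\ph$ according to \S\ref{sec:inertia}.

Let $v\in\Sigma$. We have just seen that the normal subgroup $V_v\cap\ker\ph$ of $V_v$ contains an open subgroup of the unipotent radical of a Borel subgroup of $\SL_2(F_v)$. Conjugating by an element of $V_v$ outside this Borel subgroup gives the same for a second Borel subgroup. In a suitable basis, $\ker\ph$ therefore contains
\[
e^+(a)=\mat1a01\quad\text{and}\quad e^-(b)=\mat10b1\qquad\text{for all }a,b\in I,
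\]
where $I$ is a nonzero proper ideal of $\fo_v$. With $d=1+ab$ we have
\[
e^+(a)\,e^-(b)=e^-(b/d)\,\diag(d,d^{-1})\,e^+(a/d).
\]
So $\ker\ph$ also contains $\diag(d,d^{-1})$ for all $d\in1+I^2$, and hence the principal congruence subgroup of level $I^2$.

Thus $\ph(V_v)$ is finite for each $v\in\Sigma$, and the open subgroup $\ph(W)$ of $G$ is finite. This again contradicts Corollary~\ref{cor:notanalytic}, and Theorem~\ref{thm:nonmodular} is proved. \qed

\section{A recursion on the projective line}\label{sec:line}

Following Garcia and Stichtenoth, the word `recursive' is often reserved for towers that start with a rational function field and are defined by one equation in two variables. For $q=7$ a quotient of our tower has this form.

\subsection{A pair of conics with tetrahedral symmetry}
Let $q=7$, so that $\mu_3=\{1,2,4\}\subseteq\bF_7$. We take
\[
X=\{(x:1:x^2)\},\qquad Y=\{(1:y:y^2)\}.
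\]
In either coordinate $B=\mu_3\cup\{\infty\}$, and \eqref{eq:chord} becomes
\[
Z:\quad x^2+y^8x=y^7+y.
\]

Let $A\simeq A_4$ be the subgroup of $\PGL_3(\bF_7)$ that induces the even permutations of $B$. Its Klein four-group fixes the three singular conics through $B$, and so acts trivially on the pencil. The element $\tau=\diag(1,2,4)\in A$ preserves $X$ and $Y$, and acts by $(x,y)\mapsto(4x,2y)$. Hence $A$ acts faithfully on both conics. Being defined over $\bF_7$, it also acts on $Z$, compatibly with $\pi$ and $w$.

On either conic the rational points outside $B$ are $0$ and $-\mu_3$. They form one orbit: $\tau$ permutes $-\mu_3$ cyclically, and a non-cyclic group of order prime to $7$ cannot fix $0$. Comparing divisors, we find that both quotient maps by $A$ are given by
\[
J(T)=\frac{T^3(T^3+1)^3}{(T^3-1)^3}.
\]

\begin{lem}\label{lem:h}
Let $f(T)=T(T-1)(T^2+T-1)^3$. There is $h\in\bF_7(Z)$ with $k(Z)^A=k(h)$ and
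\[
h\circ w=\frac{h}{h-1},\qquad J(x)=c\,f(h)\quad\text{for some }c\in k^\times.
\]
\end{lem}
\begin{proof}
We put
\[
r=\frac{2x+y^8}{y^2(y^3+1)^2},\qquad h=\frac{2}{r+1}.
\]
The involution $w$ sends $x$ to $-y^8-x$. So it sends $r$ to $-r$, and $h$ to $h/(h-1)$. In characteristic $7$ we have
\[
(2x+y^8)^2=y^{16}+4y^7+4y=y^4(y^3+1)^4+3y(y^3+1)(y^3-1)^3,
\]
that is, $r^2=1+3/J(y)$. As $A$ has no subgroup of index $2$, the function $r$ is $A$-invariant. The field $k(Z)^A$ has degree $2$ over $k(Y)^A=k(r^2)$, and therefore equals $k(r)=k(h)$.

It follows that $J(x)$ is a rational function of degree $8$ in $h$. Its poles on $Z$ are the four points $(b,b)$. They form one orbit, and $r(1,1)=3/4=-1$. So $J(x)$ is a polynomial in $h$.

Its zeros correspond to the $\tau$-orbits on the fibre $\pi^{-1}(0)$, over which $\pi$ is \'etale. Fixed points of $\tau$ give simple zeros, and free orbits give triple zeros. The fixed points are $(0,0)$, where $r=\infty$ and $h=0$, and $(0,\infty)$, where $r=1$ and $h=1$. The two free orbits satisfy $y^6=-1$. There $r=-1/(2y^3)$, so $r^2=-2$, which means $h^2+h-1=0$.
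\end{proof}

\subsection{The quotient tower}

\begin{thm}\label{thm:49}
Let $h_1$ be transcendental over $\bF_{49}$, and let $h_{n+1}$ be a root of the polynomial
\begin{equation}\label{eq:recursion}
\frac{f(T)-f(h_n^\ast)}{T-h_n^\ast},\qquad\text{where }h_n^\ast=\frac{h_n}{h_n-1}.
\end{equation}
Set $E_n=\bF_{49}(h_1,\ldots,h_n)$.
\begin{enumerate}
\item The polynomial \eqref{eq:recursion} is irreducible of degree $7$ over $kE_n$.
\item The tower $(E_n)$ is optimal over $\bF_{49}$.
\item The tower $(E_n)$ is not elliptic, Shimura or Drinfeld modular.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $z_1,z_2,\ldots$ be the edges of a generic path, and put $h_i=h(z_i)$. Since $A$ acts faithfully on $X$, Galois theory gives $k(Z)=k(X)(h)$. So an edge with a given generic initial vertex is determined, rationally, by its value of $h$.

The edges $z_{n+1}$ and $wz_n$ are distinct and have the same initial vertex. By Lemma~\ref{lem:h} we conclude that $h_{n+1}\neq h_n^\ast$ and $f(h_{n+1})=f(h_n^\ast)$. Thus $h_{n+1}$ is a root of \eqref{eq:recursion}, and $k(C_{n+1})=k(C_n)(h_{n+1})$. This extension has degree $7$ by Theorem~\ref{thm:tower}. Hence \eqref{eq:recursion} is irreducible over $k(C_n)$, and a fortiori over $kE_n$. In particular, up to isomorphism the tower does not depend on the choice of roots, and we may work with these $h_i$.

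(2) The extension $\bF_{49}(C_n)/E_1$ is separable of degree $12\cdot7^{n-1}$. So $\bF_{49}(C_n)/E_n$ is separable of degree $12$ by (1). By Theorem~\ref{thm:tower} and the Riemann--Hurwitz formula, the number $N(E_n)$ of rational places satisfies
\[
N(E_n)\geq\frac{1}{12}\,\#C_n(\bF_{49})\geq\frac{6}{12}\big(g(C_n)-1\big)\geq6\big(g(E_n)-1\big).
\]
This also shows that $N(E_n)$, and hence $g(E_n)$, tends to infinity.

(3) The field $\cL$ is finite over $\bigcup_nkE_n$. An embedding of the latter into a modular function field $\cM$ would extend to an embedding of $\cL$ into a finite extension of $\cM$. This is excluded by Theorem~\ref{thm:nonmodular}.
\end{proof}

\end{document}
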